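\documentclass[11pt,english]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{float}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\head}{head}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hull}{\mathcal{H}}
\newcommand{\Mach}{\mathcal{M}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}

\title{Long Cheap Talk and the Value of Payment Commitments Are Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Payment commitments and mediators can make advice credible. So can a sufficiently long conversation, whose equilibrium payoffs Aumann and Hart characterized geometrically. We ask when conversation alone achieves what these devices achieve, and prove that no algorithm can tell.

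For sender-receiver games with a fixed number of states and actions, it is undecidable whether long cheap talk has an efficient equilibrium that gives the sender $1$, or whether every equilibrium gives her $0$ and almost no welfare. This holds even among games in which a mediator, and a private lottery over money-burning commitments, attain the efficient payoffs. It holds for finite conversations, for infinite conversations, and for limits of approximate equilibria. Thus the best equilibrium payoff cannot be approximated, the value of mediation is uncomputable, and the number of rounds needed has no computable bound.

Deterministic sender commitments do not remove the obstruction. When they are followed by a conversation, both their optimal value and the existence of an efficient equilibrium are undecidable, although privately randomized commitments remain solvable in polynomial time. The construction also gives undecidability for undiscounted two-player repeated games with incomplete information on one side.
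\end{abstract}

\section{Introduction}

A homeowner must decide what to do about a leaking roof. The roofer has inspected it and knows what it needs, but some jobs suit her better than others. The homeowner discounts her advice accordingly, and may end up ordering the wrong repair.

Several institutions can help. The roofer can offer a warranty, or the two can bring in an intermediary who hears her report in private and passes on a recommendation. Both remedies need someone else: a court that verifies the state of the roof, or a third party whom both trust.

The two can also keep talking. The roofer discloses a little, they settle on how to proceed, and she discloses a little more. Exchanges of this kind can support outcomes that no single message supports, although nothing said is binding \cite{forges1990,aumann2003,krishna2004}. The value of a warranty or an intermediary is therefore what it adds to the best conversation.

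Much is known about one side of this comparison. The best mediated equilibrium solves a linear program. Geffner~\cite{geffner2026} shows that payment commitments always support an efficient equilibrium if the receiver commits first, and that the sender's best privately randomized commitment also solves a linear program. His players exchange one message after committing.

On the other side, Aumann and Hart~\cite{aumann2003} characterize the equilibrium payoffs of unrestricted conversation, known as \emph{long cheap talk}, as the starting points of certain martingales. Arieli, Geffner, and Tennenholtz~\cite{arieli2023} observe that this characterization provides no algorithm for telling whether a mediator improves on conversation. They settle the comparison for binary actions.

Can one determine, from the payoff tables, whether the players need any device at all? We show that one cannot.

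\paragraph{Conversation and mediation.}
From any program and input we construct a finite sender-receiver game in which a mediator attains full efficiency. If the program accepts, a finite conversation attains the same payoffs. If it rejects, every equilibrium of every conversation, finite or infinite, leaves the sender with nothing and loses almost all welfare. The numbers of states and actions do not depend on the input. No algorithm therefore approximates the value of long cheap talk, even on games of one fixed size. For a single message, a fixed number of states suffices for a polynomial-time algorithm~\cite{babichenko2024}.

\paragraph{Payment commitments.}
We then let the sender commit to payments before the conversation. With one message, optimizing a deterministic commitment is NP-hard, and private randomization makes the problem tractable~\cite{geffner2026}. With a conversation, the deterministic problem is undecidable, while the randomized value does not change. It is also undecidable whether sender commitments support an efficient equilibrium. So this protocol admits no effective characterization of the games in which side payments lead to efficiency.

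\subsection{Related Work}

\paragraph{Endogenous payments.}
Jackson and Wilkie~\cite{jackson2005} show that voluntary side payments can fail to produce efficiency, and Geffner, Oesterheld, and Conitzer~\cite{geffner2025} recover efficient equilibria through small staged commitments. Our starting point is Geffner's analysis of sender-receiver games~\cite{geffner2026}. We keep its payment technology and lift its restriction to a single message.

\paragraph{Long cheap talk and mediators.}
Cheap talk originates with Crawford and Sobel~\cite{crawford1982}. The theory of long conversations~\cite{aumann2003} grew out of Hart's work on repeated games~\cite{hart1985} and the geometry of bimartingales~\cite{aumann1986}. With enough players, talk can simulate a mediator \cite{gerardi2004,abraham2006}. With two, Goltsman et al.~\cite{goltsman2009} compare the institutions in the uniform-quadratic model. The closest work is that of Arieli et al.~\cite{arieli2023}, who show that mediation benefits neither player with two actions and can benefit both with three. Our results rule out an effective extension of such comparisons to all finite games.

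\paragraph{Computation.}
Babichenko et al.~\cite{babichenko2024} prove that the best one-message equilibrium is NP-hard to approximate. Paes Leme et al.~\cite{paesleme2023} optimize committed conversations of a given length between players with binary types. Basu et al.~\cite{basu2025,basu2026} study, in connection with secure computation, the semialgebraicity and decidability of hulls generated by finitely many exact splitting steps. The hull needed here also admits infinite and approximate splitting, and we do not use their results.

Our proofs borrow several tools. Jointly controlled lotteries go back to Aumann, Maschler, and Stearns~\cite{aumann1995}, and the passage from strategies to bimartingales follows Hart~\cite{hart1985}. Lemma~\ref{lem:local} is a version of the locality principle for directionally convex hulls \cite{matousek2001,kirchheim2003}. Placing counter values on a strictly convex curve, so that averaging cannot forge them, is an idea used by Monniaux~\cite{monniaux2019} for program invariants.

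\section{Model}

A \emph{sender-receiver game} $\Gamma=(\Theta,A,p,u_S,u_R)$ has finite sets of states and actions, a full-support prior $p$, and utilities $u_S,u_R:\Theta\times A\to\R$. Only the sender sees the state, and only the receiver acts. All input data are rational. We put $n:=|\Theta|$, $w:=u_S+u_R$, and
\[
W^*(\Gamma):=\sum_\theta p(\theta)\max_{a\in A}w(\theta,a).
\]
An equilibrium is \emph{efficient} if its expected welfare is $W^*(\Gamma)$. Utilities extend linearly to beliefs $\mu\in\Delta(\Theta)$ and lotteries $\alpha\in\Delta(A)$, and $u_S(\cdot,\alpha)\in\R^\Theta$ lists the sender's payoffs by state. Payoff pairs list the sender first.

\subsection{Conversations and mediators}

A \emph{conversation} has a length $L\in\mathbb N\cup\{\infty\}$ and a finite message set $M$ with $|M|\geq2$. In each round both players simultaneously announce a message. The receiver then draws an action from a lottery that depends measurably on the transcript. The case $L=\infty$ is the long cheap talk of~\cite{aumann2003}.

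A profile of behavioral strategies is an \emph{$\varepsilon$-equilibrium} if no deviation raises a player's ex ante payoff by more than $\varepsilon$. An \emph{equilibrium} is a $0$-equilibrium. A finite conversation can be padded with fixed messages that are ignored, so upper bounds for $L=\infty$ cover all lengths. For $f\in\{u_S,w\}$, let $\mathrm{CT}_f(\Gamma)$ be the supremum of the expectation of $f$ over all equilibria of all conversations.

A \emph{mediated equilibrium} is a map from reported states to lotteries over recommendations under which truthful reporting and obedience are optimal. We write $\mathrm{MED}_f(\Gamma)$ for the largest expectation of $f$ in such an equilibrium.

\subsection{Payment commitments}

Following~\cite{geffner2026}, a \emph{payment scheme} for the sender assigns to every pair $(\theta,a)$ a nonnegative transfer to the receiver and a nonnegative amount to be burned. She announces it before the state is drawn. Here the announcement is followed by an infinite conversation. Payoffs and welfare are net of payments.

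Let $\OPT_S^\infty(\Gamma)$ be the supremum of her payoff over schemes and continuation equilibria. Define $\OPT_{S,\Delta}^\infty(\Gamma)$ in the same way when she announces a finite lottery over schemes and alone sees its realization. An equilibrium of the \emph{sender-only extension} specifies a continuation equilibrium after every deterministic scheme, together with a scheme that is optimal for her given these continuations.

\begin{remark}\label{rem:lottery}
Proposition~6 of~\cite{geffner2026} states that, with one message, the privately randomized optimum equals the value of Bayesian persuasion with nonnegative compliance payments, a linear program of polynomial size. With burning alone it equals the value of ordinary persuasion. Conversation changes neither value. One message can be spelled out over several rounds, and the upper bound there uses only the optimality of the receiver's final action.
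\end{remark}

\subsection{Two-counter machines}

A \emph{two-counter machine} has two counters with values in $\mathbb N=\{0,1,\ldots\}$ and finitely many instructions, one of them initial. An \emph{increment} raises a counter and jumps to a specified instruction. A \emph{test} jumps to one instruction if a counter is zero, and otherwise lowers it and jumps to another. The remaining instructions \emph{accept} or \emph{reject}. On input $k$, the counters start at $(k,0)$.

These machines simulate Turing machines on suitably encoded inputs~\cite{minsky1967}. Hence there is a machine $\Mach_0$ whose accepted and rejected inputs are \emph{recursively inseparable}: no decidable set contains all of the former and none of the latter.

\section{Main Results}

We treat conversation without commitments first and then add payments. Table~\ref{tab:results} compares the results with the one-message case. The proofs of the two theorems are outlined in Section~\ref{sec:idea} and given in the Appendix.

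\begin{table}[H]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}p{0.28\linewidth}p{0.31\linewidth}p{0.33\linewidth}@{}}
\hline
Device & One message & Conversation\\
\hline
None & NP-hard; polynomial for fixed $n$ \cite{babichenko2024} & Undecidable, even approximately (Theorem~\ref{thm:talk})\\
Deterministic sender commitment & NP-hard \cite{geffner2026} & Undecidable (Theorem~\ref{thm:pay})\\
Privately randomized sender commitment & Polynomial \cite{geffner2026} & Polynomial (Remark~\ref{rem:lottery})\\
\hline
\end{tabular}
\caption{Deciding whether the sender's optimal payoff reaches a given threshold. Both undecidability results hold for fixed numbers of states and actions.}
\label{tab:results}
\end{table}

\subsection{The Value of Conversation}

\begin{theorem}\label{thm:talk}
Fix a two-counter machine $\Mach$ and a rational $\eta\in(0,1/4]$. From $k\in\mathbb N$ one can compute a sender-receiver game $\Gamma_k$ with $0\leq u_S\leq3/2$ and $W^*(\Gamma_k)=1$, whose prior and numbers of states and actions do not depend on $k$, such that the following hold.
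\begin{enumerate}[label=(\alph*)]
\item Some action gives the receiver $0$ in every state, and some mediated equilibrium has payoffs $(1,0)$.
\item If $\Mach$ does not reject $k$, a conversation with any message set has an equilibrium with payoffs $(1,0)$. If $\Mach$ accepts $k$, its length can be taken finite.
\item If $\Mach$ rejects $k$, every equilibrium of every conversation gives the sender $0$ and has welfare at most $\eta$. Moreover, for every $\delta>0$ there is $\varepsilon>0$ such that every $\varepsilon$-equilibrium of every conversation gives the sender at most $\delta$ and has welfare at most $\eta+\delta$.
\end{enumerate}
\end{theorem}

By (a), the mediated values are always $1$. Privately randomized burning also gives the sender $1$, by Remark~\ref{rem:lottery}, and receiver-first commitments with one message attain welfare $1$ by \cite[Theorem~2]{geffner2026}. Depending on the machine's answer, these devices are either unnecessary or responsible for nearly all of the surplus. Taking $\Mach=\Mach_0$ gives the following.

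\begin{corollary}\label{cor:talk}
There is an integer $n_0$ such that no algorithm performs any of the following tasks on all games with at most $n_0$ states and $n_0$ actions, for either $f\in\{u_S,w\}$:
\begin{enumerate}[label=(\roman*)]
\item deciding whether some conversation has an efficient equilibrium;
\item approximating $\mathrm{CT}_f(\Gamma)$ within additive error $1/3$;
\item deciding whether $\mathrm{CT}_f(\Gamma)=\mathrm{MED}_f(\Gamma)$.
\end{enumerate}
This remains true if only finite conversations are allowed. Parts (ii) and (iii) also remain true if $\mathrm{CT}_f$ is replaced by the limit, as $\varepsilon\to0$, of its analogue for $\varepsilon$-equilibria.
\end{corollary}

Indeed, each task would separate the accepted inputs of $\Mach_0$ from the rejected ones. For a given finite length and message set, the existence of an efficient equilibrium is a first-order statement about real numbers, and so is decidable by Tarski's theorem. The length must therefore be the obstacle.

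\begin{corollary}\label{cor:length}
Among games with at most $n_0$ states and actions in which a finite conversation with binary messages has an efficient equilibrium, the shortest such length is not bounded by any computable function of the game.
\end{corollary}

\subsection{Sender Commitments}

Payments let the sender rewrite the incentives on which Theorem~\ref{thm:talk} relies, and promises at outcomes that never occur cost her nothing. They still do not make the problem decidable.

\begin{theorem}\label{thm:pay}
Fix a two-counter machine $\Mach$.
\begin{enumerate}[label=(\alph*)]
\item The games of Theorem~\ref{thm:talk} satisfy $\OPT_{S,\Delta}^\infty(\Gamma_k)=1$. They satisfy $\OPT_S^\infty(\Gamma_k)<1$ if $\Mach$ rejects $k$, and $\OPT_S^\infty(\Gamma_k)=1$ otherwise.
\item From $k$ one can compute a game $\Gamma_k'$ of size independent of $k$, with $W^*(\Gamma_k')=1$, such that the following holds. If $\Mach$ rejects $k$, equilibrium welfare in the sender-only extension is bounded away from $1$. Otherwise that extension has an efficient equilibrium.
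\end{enumerate}
\end{theorem}

\begin{corollary}
For games with fixed, sufficiently large numbers of states and actions, it is undecidable whether $\OPT_S^\infty(\Gamma)\geq1$, whether private randomization raises the sender's optimal payoff, and whether sender-only commitments support an efficient equilibrium.
\end{corollary}

\subsection{How a Conversation Computes}\label{sec:idea}

Two quantities evolve during a conversation: the receiver's belief, and the vector of continuation payoffs of the sender's types. A disclosure moves the belief, but the sender must be indifferent about what she discloses, so it leaves the payoffs fixed. A jointly controlled lottery moves the payoffs and leaves the belief fixed. We store the machine's current instruction in the belief and its counters in the payoffs.

The instructions form a directed graph. Each vertex has a belief, and each edge has its own block of payoff coordinates, which we call a register. At a vertex, a lottery either ends the conversation or moves the data from an incoming register to an outgoing one, updating it on the way. A disclosure then either ends the conversation or moves the belief along that edge. Every run that avoids rejection yields an equilibrium in this way.

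The main work is to exclude all other conversations. The product of a belief coordinate and a payoff coordinate is a martingale. We arrange that most such products vanish when the conversation ends, so they must vanish throughout. This confines the belief to the lines spanned by the edges, and it can move only while the data occupy a single register. A local argument shows that edges are traversed only forward and that each vertex applies its rule.

The players might still pass off a counter value as an average of other values, and so take both branches of a test. We encode the value $k$ by the point $(2^{-k},4^{-k})$ on a parabola. After each decrement, a lottery sends the conversation with positive probability to a countdown that only suitable points survive. This makes the forgery impossible.

In our equilibria the action lottery is settled after fewer than four rounds on average. Whether the first disclosure is credible nevertheless depends on the entire computation.

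\section{Connection to Repeated Games}

Consider an undiscounted two-player repeated game with observed actions, in which a state is drawn once from a full-support prior $p$ and shown to player~1. Each player has at least two actions. Hart~\cite{hart1985} proves that a vector $v_0\in\R^\Theta$ and a number $\beta_0$ are the players' payoffs in a uniform equilibrium if and only if $(p,v_0,\beta_0)$ starts a martingale $(\mu_t,v_t,\beta_t)$ with the following properties. It is adapted to finite fields, its payoff coordinates are bounded by the largest absolute stage payoff, and each step leaves $\mu_t$ or $v_t$ unchanged. Its limit $(\mu,v,\beta)$ almost surely satisfies three conditions:
\begin{enumerate}[label=(H\arabic*)]
\item for every belief $\mu'$, the number $\mu'\cdot v$ is at least player~1's minmax value in the average game at $\mu'$;
\item $\beta$ is at least the convexification, evaluated at $\mu$, of player~2's minmax value in the average game;
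\item some distribution over action profiles has payoff vectors $c_1,c_2\in\R^\Theta$ with $v\geq c_1$, $\mu\cdot v=\mu\cdot c_1$, and $\beta=\mu\cdot c_2$.
\end{enumerate}
This characterization cannot be made effective.

\begin{corollary}\label{cor:repeated}
For these repeated games, with fixed and sufficiently large numbers of states and actions, no algorithm distinguishes games in which some uniform equilibrium gives player~1 expected payoff $1$ from games in which every uniform equilibrium gives her $0$.
\end{corollary}

The stage game is $\Gamma_k$, with two payoff-irrelevant actions for the sender. Appendix~\ref{app:repeated} gives the details.

\section{Conclusion}

Mediators and privately randomized commitments lead to linear programs. The benchmark against which they should be judged, unrestricted conversation, cannot be computed or approximated. Deterministic sender commitments inherit undecidability when a conversation follows them. General theories of when these devices are needed must therefore restrict the games or the conversations.

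Our games are large and have carefully aligned payoffs. We do not know the least number of states or actions at which undecidability appears, or what happens for generic payoffs. The tolerance in Theorem~\ref{thm:talk}(c) depends on $k$, so the theorem does not preclude algorithms for a prescribed $\varepsilon>0$. It also remains open whether efficiency is decidable when simultaneous or sender-first commitments precede a conversation.

\appendix

\section{From Machines to Networks}\label{app:networks}

Write vectors of $\R^5$ as $z=(m,\xi_1,\zeta_1,\xi_2,\zeta_2)$, and call the first coordinate $m(z)$ the \emph{mass}. Let
\[
K:=\{z:0\leq\xi_\ell\leq m\text{ and }0\leq\zeta_\ell\leq m\text{ for }\ell=1,2\}.
\]
A \emph{network} consists of the following.
\begin{itemize}
\item A finite directed graph $(V,E)$ without loops, in which any two vertices are joined by at most one edge, counting both directions. A \emph{root} $o$ has no incoming edges.
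\item For each edge $f\in\out(o)$, a rational \emph{start vector} in $K$ of mass one. We let $K_f$ be the ray it spans, and put $K_f:=K$ for all other edges.
\item For each $q\neq o$, a \emph{rule}: a rational polyhedral cone $R_q\subseteq K\times K^{\out(q)}$ whose elements $(z,(z_f))$ satisfy $\sum_f m(z_f)\leq2m(z)$. We call $z$ the input and the $z_f$ the outputs.
\end{itemize}

For $q\neq o$, put $F_0(q):=\R^5$ and
\[
F_{d+1}(q):=\{z:\text{some }(z,(z_f))\in R_q\text{ has }z_f\in F_d(\head f)\text{ for all }f\}.
\]
These are polyhedral cones, decreasing in $d$. A vector \emph{survives at $q$} if it lies in all of them. The surviving vectors form a closed convex cone. The possible outputs for a given input form a compact set, so a surviving input has a tuple of outputs that all survive at the heads of their edges.

An \emph{execution} is a rooted tree whose nodes are labeled by pairs $(e,z)$ with $e\in E$, $z\in K_e$, and $m(z)=1$. Its first node carries an edge leaving $o$. For each node $(e,z)$ there must be a tuple $(z,(z_f))\in R_{\head e}$ whose outputs have mass zero or one, and the children of the node are the pairs $(f,z_f)$ with $z_f\neq0$. A node thus has at most two children.

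\paragraph{The network of a machine.}
Encode counter values by
\[
z(k_1,k_2):=(1,2^{-k_1},4^{-k_1},2^{-k_2},4^{-k_2}).
\]
Let $P_\ell$ be the linear map that divides $\xi_\ell$ by $2$ and $\zeta_\ell$ by $4$. It increments counter $\ell$. Let $Z_\ell:=\{z\in K:\xi_\ell=\zeta_\ell=m\}$.

The network $N_k$ has a vertex for each instruction of $\Mach$ and a \emph{checker} for each counter. Their rules are as follows, where $z$ is the input and all vectors lie in $K$.
\begin{itemize}
\item An increment of counter $\ell$ sends $P_\ell z$ to the next instruction.
\item A test of counter $\ell$ requires $z=z'+P_\ell z''$ with $z'\in Z_\ell$. It sends $z'$ to the instruction for the zero case. It sends $z''$ both to the instruction for the nonzero case and to checker $\ell$.
\item Checker $\ell$ requires $z=z'+P_\ell z''$ with $z'\in Z_\ell$, and sends $z''$ to itself.
\item Accepting instructions allow every $z\in K$, and rejecting instructions allow only $z=0$. Neither has outputs.
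\end{itemize}
Each of these links is realized by a path through two new \emph{relay} vertices, whose single output equals their input. The root has an edge to the initial instruction, with start vector $z(k,0)$.

Finally, we add a part that only the mediator will be able to use. It has a relay $u$, a vertex $u'$ without outputs, and edges $f_1=(o,u)$, $f_2=(u,u')$, and $f_3=(o,u')$. The start vectors of $f_1$ and $f_3$ are $z(0,0)$ and $z(1,1)$. The rule of $u'$ allows exactly the nonnegative multiples of $z(0,0)/8+z(1,1)$.

\begin{lemma}\label{lem:machine}
If $\Mach$ does not reject $k$, then $N_k$ has an execution, which is finite if $\Mach$ accepts $k$. If $\Mach$ rejects $k$, no start vector survives at the head of its edge.
\end{lemma}

\begin{proof}
For the first claim, follow the run. At each test or checker with input $z(k_1,k_2)$, take $z''=0$ if $k_\ell=0$, and $z'=0$ otherwise. Each branch that enters a checker counts down and ends.

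For the second claim, the start vectors of $f_1$ and $f_3$ do not survive, since $u'$ allows neither. It remains to show that, if a configuration's encoding survives at its instruction, the same holds for the next configuration. A rejecting run from a surviving start would then put a vector of mass one at a rejecting instruction, which is impossible.

Increments are immediate. Consider a test of counter $\ell$, and for $b\in\mathbb N$ define the linear functional
\[
\phi_b(z):=\zeta_\ell-3\cdot2^{-b-1}\xi_\ell+2^{-2b-1}m.
\]
For $z\in Z_\ell$ and $d\in\mathbb N$,
\begin{equation}\label{eq:parabola}
\phi_b(P_\ell^dz)=m(z)(2^{-d}-2^{-b})(2^{-d}-2^{-b-1})\geq0.
\end{equation}
For $z\in K$, we have $\phi_b(P_\ell^{b+2}z)\geq m(z)(2^{-2b-1}-3\cdot2^{-2b-3})\geq0$. Applying the checker's rule $b+2$ times writes any vector that survives there as a sum of vectors of these two forms. Hence every $\phi_b$ is nonnegative on such vectors.

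Suppose $z=z(k_1,k_2)$ survives at the test, and write $z=z'+P_\ell z''$ with surviving outputs. If $k_\ell=0$, then
\[
m(z')+m(z'')=m(z)=\xi_\ell(z)\leq m(z')+m(z'')/2,
\]
so $z''=0$ and $z'=z$. If $b:=k_\ell\geq1$, then
\[
0=\phi_b(z)=\phi_b(z')+\tfrac14\phi_{b-1}(z'').
\]
The last term is nonnegative because $z''$ survives at the checker. By \eqref{eq:parabola} with $d=0$, $\phi_b(z')>0$ unless $z'=0$. Thus $z'=0$ and $z''=P_\ell^{-1}z$. In both cases the next configuration survives.
\end{proof}

\section{Bimartingales: Shared Constructions}\label{app:bimartingales}

Let $X$ be a compact convex subset of a Euclidean space, and let $Y$ be a Euclidean space. A \emph{bimartingale} is a martingale $(x_t,y_t)$ in $X\times Y$, adapted to finite fields and with a deterministic start, such that on each atom at time $t$ the next step leaves $x_t$ unchanged or leaves $y_t$ unchanged. A function is \emph{bi-affine} if it is affine in each of $x$ and $y$ separately. Such a function of a bimartingale is a martingale.

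Let $T\subseteq X\times Y$ be compact. The \emph{error} of a bimartingale with finitely many steps is the expected distance from its endpoint to $T$. Let $\Hull(T)$ be the set of limits of starting points of finite bimartingales whose errors tend to zero. This set is closed and contains $T$. By Jensen's inequality, a starting point's distance from $\conv T$ is at most the error. Hence $\Hull(T)$ is a compact subset of $\conv T$.

\begin{lemma}\label{lem:measure}
For each $\omega\in\Hull(T)$ there is a probability measure $\nu$ on $T$ with $\int\phi\,d\nu=\phi(\omega)$ for every bi-affine $\phi$. In particular, bi-affine equations and weak inequalities that hold on $T$ hold on $\Hull(T)$.
\end{lemma}

\begin{proof}
Take bimartingales witnessing $\omega\in\Hull(T)$, and move each endpoint $(x,y)$ to a nearest point $(x',y')\in T$. Since $x$ and $y'$ are bounded, passing through $(x,y')$ shows that $\phi$ changes by at most a constant times the distance moved. Any weak limit point of the laws of $(x',y')$ has the required property.
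\end{proof}

For an open set $O$, call a point of $\Hull(T)\setminus O$ an \emph{exit} if it has the same $x$ or the same $y$ as some point of $\Hull(T)\cap\overline O$. Let $T_O$ be the compact set consisting of $T\cap\overline O$ and all exits.

\begin{lemma}\label{lem:local}
$\Hull(T)\cap O\subseteq\Hull(T_O)$.
\end{lemma}

\begin{proof}
By compactness, the starting points of bimartingales with error at most $\varepsilon$ approach $\Hull(T)$ uniformly as $\varepsilon\to0$.

Let $\omega\in\Hull(T)\cap O$. Take bimartingales with errors at most $\varepsilon_d\to0$, where $\varepsilon_d>0$, whose starting points lie in $O$ and tend to $\omega$. The conditional error is a nonnegative martingale. With probability at least $1-\sqrt{\varepsilon_d}$ it never exceeds $\sqrt{\varepsilon_d}$; call such paths typical. All points of typical paths approach $\Hull(T)$ uniformly, and their endpoints approach $T$.

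Stop each bimartingale when it first leaves $O$, or at its end. Choose one typical path for each $d$, and consider a limit point of their stopped positions. If it comes from paths that never leave $O$, it lies in $T\cap\overline O$. Otherwise, each stopped position lies outside $O$ and shares $x$ or $y$ with its predecessor in $O$. Passing to a subsequence shows that the limit is an exit. So the stopped positions of typical paths approach $T_O$ uniformly.

The expected distance from the stopped position to $\conv T$ is at most $\varepsilon_d$. The other paths therefore contribute $O(\sqrt{\varepsilon_d})$ to its expected distance from $T_O$.
\end{proof}

\paragraph{The target set of a network.}
Let $Y:=(\R^5)^E$. We call the block $y_e$ \emph{register $e$}, write $\iota_e:\R^5\to Y$ for its inclusion, and put $m(y):=\sum_e m(y_e)$. We say that $y$ \emph{lies in register $e$} if its other blocks vanish. Let $\hat q\in\R^V$ be the unit vector of $q$.

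The set of \emph{stations} is $J:=(V\setminus\{o\})\cup E$. Station $j$ has a point $x^j\in\R^V$ and a rational polyhedral cone $C_j\subseteq Y$. For an edge $f=(q,r)$,
\[
x^f:=2\hat q-\hat r,\qquad C_f:=\iota_fK_f.
\]
For a vertex $q\neq o$, we put $x^q:=\hat q$ and
\[
C_q:=\Big\{\sum_{e\in\inn(q)}\iota_ez_e-\frac14\sum_{f\in\out(q)}\iota_fz_f\;:\;
z_e\in K,\ \Big(\sum_ez_e,(z_f)\Big)\in R_q\Big\}.
\]
The mass of such a vector is at least half of its input mass, and no entry exceeds the input mass in absolute value. Hence
\begin{equation}\label{eq:pointed}
\|c\|_\infty\leq2m(c)\qquad\text{for all }j\in J,\ c\in C_j.
\end{equation}
For a compact convex $X\subseteq\R^V$ containing $[-1,2]^V$, define
\[
T:=(X\times\{0\})\cup\bigcup_{j\in J}\{x^j\}\times\{c\in C_j:m(c)\leq1\}.
\]

\begin{lemma}\label{lem:sound}
If $(\hat o,y)\in\Hull(T)$ for some $y\neq0$, then some start vector survives at the head of its edge.
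\end{lemma}

\begin{proof}
Write $\Hull:=\Hull(T)$. By \eqref{eq:pointed}, every point of $\Hull$ with $y\neq0$ has $0<m(y)\leq1$.

\medskip\noindent\textbf{Confinement.}
The bi-affine functions $(1-\sum_qx_q)y$ and $x_ry_e$, where $r$ is not an endpoint of $e$, vanish on $T$ and hence on $\Hull$. So every $(x,y)\in\Hull$ with $y\neq0$ has $\sum_qx_q=1$ and satisfies the following.
\begin{enumerate}[label=(C\arabic*)]
\item If $x_q\neq0$, then $y$ is supported on edges incident to $q$. If also $x_r\neq0$ for some $r\neq q$, then an edge joins $q$ and $r$, and $y$ lies in its register.
\item If $y$ lies in the register of an edge joining $q$ and $r$, then $x$ lies on the line through $\hat q$ and $\hat r$.
\end{enumerate}

\noindent\textbf{No overshooting.}
Let $(x,y)\in\Hull$, where $y\neq0$ lies in register $f=(q,r)$. We claim that $x_r\leq1$. Otherwise, for all small $\rho>0$, the point belongs to
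\[
O:=\{x_r>1+\rho,\ x_q<-\rho,\ m(y)>\rho\}.
\]
There is no edge $(r,q)$, so $T\cap\overline O$ is empty. By (C1) and (C2), every point of $\Hull\cap\overline O$ has its $y$ in register $f$ and its $x$ on the line of $f$. By (C2), every exit also has its $x$ on this line, where the first two conditions defining $O$ coincide. An exit therefore has $x_r\leq1+\rho$ or $m(y)\leq\rho$. Thus the bi-affine function $(x_r-1)m(y)$ is at most $O(\rho)$ on $T_O$. By Lemmas~\ref{lem:measure} and~\ref{lem:local}, the same bound holds at our point. Letting $\rho\to0$ gives a contradiction.

\medskip\noindent\textbf{One step of the computation.}
Let $(\hat q,y^0)\in\Hull$ with $y^0\neq0$. For small $\rho>0$, take $O:=\{x_q>\rho,\ m(y)>\rho\}$.

Consider an exit $(x,y)$ with $m(y)>\rho$, so that $x_q\leq\rho$. Its $y$ is supported on edges incident to $q$. This follows from (C1), applied to the point of $\Hull\cap\overline O$ if the two share $y$, and to the exit itself if they share $x$. Since the coordinates of $x$ sum to one, some $r\neq q$ has $x_r\neq0$. Hence $y$ lies in the register of an edge joining $q$ and $r$, the point $x$ lies on its line, and $x_r\geq1-\rho$.

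Lemmas~\ref{lem:measure} and~\ref{lem:local} give a measure on $T_O\subseteq\Hull$ that represents $(\hat q,y^0)$ for all bi-affine functions. Let $\nu$ be a weak limit point of these measures as $\rho\to0$. It represents the same point. Every $(x,y)$ in its support with $y\neq0$ is of one of four kinds:
\begin{enumerate}
\item $q\neq o$, $x=\hat q$, and $y\in C_q$;
\item $x=x^f$ and $y\in C_f$ for an edge $f$ leaving $q$;
\item $x=\hat r$ and $y$ lies in register $f$ for an edge $f=(q,r)$;
\item $x$ lies on the line of an edge $(r,q)$, and $x_r\geq1$.
\end{enumerate}
The first two kinds come from $T\cap\overline O$ and the last two from exits. For the third, the bound $x_r\geq1$ is an equality because there is no overshooting.

For an edge $(r,q)$, the function $x_rm(y)$ vanishes at $(\hat q,y^0)$. On the support of $\nu$ it is positive at points of the fourth kind for this edge and zero elsewhere. The fourth kind therefore has measure zero.

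Now integrate $(2-x_q)y$, which vanishes at points of the second kind. We obtain
\begin{equation}\label{eq:step}
y^0=c+\sum_{f\in\out(q)}\iota_fz_f.
\end{equation}
Here $c\in C_q$, or $c=0$ if $q=o$. For $f=(q,r)$, the vector $z_f$ belongs to the closed convex cone generated by
\[
A_f:=\{z:(\hat r,\iota_fz)\in\Hull\}.
\]

\noindent\textbf{Survival.}
We show by induction on $d$ that $A_e\subseteq F_d(\head e)$ for every edge $e$. The case $d=0$ is trivial. Let $0\neq z\in A_e$ and $q=\head e$. By \eqref{eq:step}, $\iota_ez-\sum_f\iota_fz_f\in C_q$, where $z_f\in F_d(\head f)$ by the induction hypothesis. Reading off the registers gives $(z,(4z_f))\in R_q$. Hence $z\in F_{d+1}(q)$.

Finally, apply the preceding step at $(\hat o,y)$. By \eqref{eq:step}, $y$ is supported on edges $f$ leaving $o$, and each $y_f$ survives at the head of $f$. Integrating $x_oy$ against the same measure shows that $y_f\in K_f$. Some $y_f$ is nonzero, and it is a positive multiple of the start vector of $f$.
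\end{proof}

\section{Proof of Theorem~\ref{thm:talk}}\label{app:talk}

\subsection{The Game}

Use the network $N_k$, and let $I$ index the $5|E|$ coordinates of $Y$. The game has a \emph{control state} for each $q\in V$, two \emph{data states} $(i,\pm1)$ for each $i\in I$, and two \emph{marker states} $(j,\pm1)$ for each $j\in J$. Put
\[
\kappa:=\frac1{2|V|+1+2|I|+2|J|},\qquad
\gamma:=\frac{\eta}{8n},\qquad
X:=[-2,1/\kappa]^V.
\]
For $x\in[-1,2]^V$ with coordinate sum one, let $\mu^x$ be the belief that gives $\kappa(2+x_q)$ to each control state $q$ and $\kappa$ to every other state. The prior is $p:=\mu^{\hat o}$.

A \emph{label} is a pair $\lambda=(j,s)\in J\times\{\pm1\}$. Its \emph{forbidden state} is the marker $\theta_\lambda:=(j,-s)$. Its belief $\mu_\lambda$ is obtained from $\mu^{x^j}$ by moving the probability of $(j,-s)$ to $(j,s)$. Thus $\mu^{x^j}$ is the average of $\mu_{(j,1)}$ and $\mu_{(j,-1)}$. Also, $\mu_\lambda(\theta_\lambda)=0$ and $\mu_\lambda(\theta_{\lambda'})\geq\kappa$ for $\lambda'\neq\lambda$.

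There are three kinds of actions.
\begin{itemize}
\item A \emph{productive action} $(\lambda,g)$ consists of a label $\lambda=(j,s)$ and a vertex $g$ of the polytope $\{c\in C_j:m(c)=1\}$. The sender gets $1\pm\gamma g_i$ in data state $(i,\pm1)$ and $1$ in all other states. The receiver gets $1-u_S-\ind{\theta=\theta_\lambda}/\kappa$.
\item A \emph{challenge} $(\lambda,\theta')$ consists of a label and a state. The sender gets $0$. The receiver gets $\eta(\ind{\theta=\theta'}-\mu_\lambda(\theta'))-\ind{\theta=\theta_\lambda}/\kappa$.
\item The \emph{safe action} gives both players $0$.
\end{itemize}
The game is computable, and $k$ affects only the two productive actions of one start edge. By \eqref{eq:pointed}, $\|g\|_\infty\leq2$, so productive actions give the sender between $1/2$ and $3/2$. Welfare is $1$ at a productive action outside its forbidden state, and at most $\eta$ otherwise. Hence $W^*(\Gamma_k)=1$ and
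\begin{equation}\label{eq:welfare}
w\leq\eta+2u_S.
\end{equation}

At a belief $\mu$, the receiver's payoffs from actions with label $\lambda$ satisfy
\begin{align}
u_R(\mu,(\lambda,g))&\leq2\gamma\|\mu-\mu_\lambda\|_1-\mu(\theta_\lambda)/\kappa,\notag\\
\max_{\theta'}u_R(\mu,(\lambda,\theta'))&\geq4\gamma\|\mu-\mu_\lambda\|_1-\mu(\theta_\lambda)/\kappa.\label{eq:challenge}
\end{align}
The first bound uses $\mu_\lambda(i,1)=\mu_\lambda(i,-1)$. The second holds because some coordinate of $\mu-\mu_\lambda$ is at least $\|\mu-\mu_\lambda\|_1/(2n)$. At $\mu_\lambda$, all actions with label $\lambda$ give the receiver $0$, and actions with other labels give at most $\eta-1$. Consequently,
\begin{equation}\label{eq:pin}
(\lambda,g)\text{ is a best response at }\mu
\quad\Longleftrightarrow\quad\mu=\mu_\lambda,
\end{equation}
and its expected payoffs at that belief are $(1,0)$.

We translate beliefs and payoff vectors into the coordinates of Appendix~\ref{app:bimartingales} by the map $\Phi(\mu,v):=(x,y)$, where
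\[
x_q:=\mu(q)/\kappa-2,\qquad
y_i:=\frac{v_{(i,1)}-v_{(i,-1)}}{2\gamma}.
\]
This map is Lipschitz and takes bimartingales in $\Delta(\Theta)\times\R^\Theta$ to bimartingales in $X\times Y$.

\subsection{Part (a): The Mediator}

Write $z':=z(0,0)/4$ and $z'':=z(1,1)/4$. Define $c_j\in C_j$ by
\begin{gather*}
c_{f_1}:=\iota_{f_1}z',\qquad
c_{f_2}:=\tfrac18\iota_{f_2}z',\qquad
c_{f_3}:=\iota_{f_3}z'',\\
c_u:=\iota_{f_1}z'-\tfrac14\iota_{f_2}z',\qquad
c_{u'}:=\tfrac18\iota_{f_2}z'+\iota_{f_3}z'',
\end{gather*}
and $c_j:=0$ otherwise. Their sum $y$ has mass one. We have $c_u+2c_{f_2}-c_{f_1}=0$ and $c_{u'}-c_{f_2}-c_{f_3}=0$, so $\sum_jx^j_qc_j=0$ for all $q\neq o$. Each $x^j$ has coordinate sum one, so this sum equals $y$ for $q=o$. Therefore,
\begin{equation}\label{eq:flow}
\sum_j\mu^{x^j}(\theta)c_j=p(\theta)y\qquad\text{for every }\theta.
\end{equation}

Draw $j$ with probability $m(c_j)$ and $s$ uniformly. Given $\lambda=(j,s)$, independently draw a state from $\mu_\lambda$ and a vertex $g$ with mean $c_j/m(c_j)$. Taking masses in \eqref{eq:flow} shows that the state has law $p$. Let the mediator recommend $(\lambda,g)$ according to its conditional law given the reported state.

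By \eqref{eq:flow}, the mean of $g$ is $y$ after every report, so truthful reporting is optimal. The posterior after $(\lambda,g)$ is $\mu_\lambda$, so obedience is optimal by \eqref{eq:pin}. The payoffs are $(1,0)$.

\subsection{Part (b): From Executions to Equilibria}\label{app:complete}

Read messages as bits through a fixed surjection $M\to\{0,1\}$. We use two operations. To toss a \emph{coin}, both players send fair bits, which are added modulo two. No unilateral deviation changes the law of the result. To \emph{split} a full-support belief $\mu=(\mu_0+\mu_1)/2$, type $\theta$ sends bit $b$ with probability $\mu_b(\theta)/(2\mu(\theta))$. The posterior is then $\mu_b$. All messages not specified below are uniformly random and ignored.

Take the execution from Lemma~\ref{lem:machine}, and begin at its first node. At a node $(e,z)$ with $e=(q,r)$, the belief is $\mu^{\hat q}$ and the \emph{current vector} is $\iota_ez$. Play proceeds as follows.
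\begin{enumerate}
\item The sender splits the belief into $\mu^{x^e}$ and $\mu^{\hat r}$. In the first case, the conversation closes at station $e$ with the same current vector.
\item In the second case, the players toss two coins. They move to each child $(f,z_f)$ with probability $1/4$. With the remaining probability, the conversation closes at station $r$ with current vector $c/m(c)$, where
\[
c:=\iota_ez-\frac14\sum_f\iota_fz_f\in C_r.
\]
That probability is $m(c)\geq1/2$.
\item To \emph{close} at station $j$, the sender splits $\mu^{x^j}$ into $\mu_{(j,1)}$ and $\mu_{(j,-1)}$. At the resulting belief $\mu_\lambda$, the receiver plays $(\lambda,g)$, drawing the vertex $g$ so that its mean is the current vector.
\end{enumerate}
The last step is possible because the current vector lies in $C_j$ and has mass one. Under every unilateral deviation the conversation closes almost surely, so the action after the remaining transcripts is irrelevant.

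Splits leave the current vector unchanged, and coins preserve its mean. Under every sender strategy it is thus a bounded martingale, and the mean of $g$ equals its initial value. Every sender type is therefore indifferent among all strategies. Under every receiver strategy, the final posterior is some $\mu_\lambda$, where the best payoff is $0$. The profile is an equilibrium with payoffs $(1,0)$. If the execution is finite, the conversation closes within a bounded number of rounds.

\begin{remark}
Every finite history has positive probability in this equilibrium, and the argument applies after each of them. The equilibrium also respects the favorable tie-breaking of~\cite{geffner2026}. The receiver's other best responses give the sender no more. Given the state, the sender's messages give the receiver equal payoffs, except for a message that makes the state forbidden, which she never sends.
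\end{remark}

\subsection{Part (c): From Equilibria to Computations}\label{app:sound}

Let $G$ be the compact set of pairs $(\mu,v)\in\Delta(\Theta)\times[0,2/\kappa]^\Theta$ for which some lottery $\alpha$ over best responses at $\mu$ satisfies
\[
v\geq u_S(\cdot,\alpha),\qquad \mu\cdot v=\mu\cdot u_S(\cdot,\alpha).
\]
Thus $v_\theta$ can exceed the actual payoff only when $\mu(\theta)=0$. We first show that this slack does not help.

\begin{lemma}\label{lem:zero}
If $\Mach$ rejects $k$ and $(p,v^0)\in\Hull(G)$, then $v^0=0$.
\end{lemma}

\begin{proof}
The following bi-affine inequalities hold on $G$, and hence on $\Hull(G)$:
\begin{align}
\mu(\theta')(3v_\theta-v_{\theta'})&\geq0&&\text{for all }\theta,\theta',\label{eq:ratio}\\
\mu(\theta)-\kappa\,\mu\cdot v&\geq0&&\text{for all data states }\theta.\label{eq:support}
\end{align}
For the first, every action has $u_S(\theta',a)\leq3u_S(\theta,a)$. For the second, $\mu\cdot v>0$ requires a productive best response. Then \eqref{eq:pin} gives $\mu(\theta)=\kappa$ and $\mu\cdot v\leq1$.

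Suppose $v^0\neq0$. By \eqref{eq:ratio}, all its coordinates are positive. For small $\rho>0$, the point $(p,v^0)$ thus lies in $O:=\{\min_\theta v_\theta>\rho\}$. Let $(\mu,v)\in G_O$ and $(x,y):=\Phi(\mu,v)$.

If $(\mu,v)\in G\cap\overline O$, then $\mu\cdot v>0$. So $\mu=\mu_\lambda$ for some label $\lambda$, which is the label of every productive action in $\alpha$. The vector $v$ agrees with $u_S(\cdot,\alpha)$ on data states. Hence $y=\sum_g\alpha(\lambda,g)g$, which gives $(x,y)\in T$ and $m(y)=\mu\cdot v$.

If $(\mu,v)$ is an exit, then $\min_\theta v_\theta\leq\rho$. All data states have positive probability under $\mu$. This follows from \eqref{eq:support}, applied to the point of $\Hull(G)\cap\overline O$ if the two share $\mu$, and to the exit itself if they share $v$. By \eqref{eq:ratio}, $0\leq v_{\theta'}\leq3\rho$ whenever $\mu(\theta')>0$. So both $y$ and $\mu\cdot v$ are $O(\rho)$.

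It follows that $\Phi(G_O)$ lies within $O(\rho)$ of $T$, and that $|m(y)-\mu\cdot v|=O(\rho)$ on $G_O$. By Lemma~\ref{lem:local}, $(p,v^0)\in\Hull(G_O)$. Apply $\Phi$ to the witnessing bimartingales and let $\rho\to0$. We obtain $(\hat o,y^0):=\Phi(p,v^0)\in\Hull(T)$, and Lemma~\ref{lem:measure} gives $m(y^0)=p\cdot v^0>0$. This contradicts Lemmas~\ref{lem:machine} and~\ref{lem:sound}.
\end{proof}

\paragraph{A bimartingale from an $\varepsilon$-equilibrium.}
Fix an $\varepsilon$-equilibrium of an infinite conversation, with sender payoff $U_S$. Divide each round into a \emph{sender step} and a \emph{receiver step}, which append the two messages to the history in turn. Let $h_t$ be the history after $t$ steps and $\mu_t$ the posterior. The posterior changes only at sender steps, and it converges to the posterior $\mu_\infty$ given the transcript. Let $\alpha$ be the receiver's final lottery.

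Let $b_\theta(h)\in[0,3/2]$ be the supremum of the payoffs that type $\theta$ can obtain from $h$ against the receiver's strategy. It cannot increase at a sender step, and its mean is preserved at a receiver step. Since $\theta$ can imitate a type drawn from $\mu_t$,
\begin{equation}\label{eq:imitate}
b(h_t)\geq\E[u_S(\cdot,\alpha)\mid h_t].
\end{equation}
Define $v_0:=b(h_0)$. Keep $v_t$ fixed at sender steps, and at receiver steps put
\[
2-v_{t+1,\theta}:=(2-v_{t,\theta})\,\frac{2-b_\theta(h_{t+1})}{2-b_\theta(h_t)}.
\]
Then $(\mu_t,v_t)$ is a bimartingale, and $b(h_t)\leq v_t\leq2$ by induction. By \eqref{eq:imitate}, its limit satisfies $v_\infty\geq u_S(\cdot,\alpha)$ almost surely.

Consider the continuous function
\[
\Lambda(\mu,v,\alpha):=\mu\cdot(v-u_S(\cdot,\alpha))+\Big(\max_au_R(\mu,a)-u_R(\mu,\alpha)\Big)
\]
on the compact set where $u_S(\cdot,\alpha)\leq v\leq2$. It is nonnegative and vanishes only if $(\mu,v)\in G$. At $(\mu_\infty,v_\infty,\alpha)$, its first term has expectation $p\cdot v_0-U_S\in[0,\varepsilon]$. Its second term has expectation at most $\varepsilon$, since the receiver can change the final action alone.

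By compactness, $\E\dist((\mu_\infty,v_\infty),G)$ tends to zero with $\varepsilon$, uniformly over conversations and $\varepsilon$-equilibria. By bounded convergence, the same is true of the error after truncation at a sufficiently late step. Along any sequence of $\varepsilon$-equilibria with $\varepsilon\to0$, every limit point of $(p,v_0)$ therefore lies in $\Hull(G)$.

If $\Mach$ rejects $k$, Lemma~\ref{lem:zero} gives $v_0\to0$, and hence $U_S\to0$. Together with \eqref{eq:welfare}, this proves both assertions of (c).

\section{Proof of Theorem~\ref{thm:pay}}\label{app:pay}

Obtain $\Gamma_k'$ from $\Gamma_k$ by deleting the safe action and changing the sender's payoff from each challenge with label $\lambda$ to
\[
\frac12+\frac{\ind{\theta=\theta_\lambda}}{2\kappa}.
\]
Every constant action now gives her expected payoff $1$ under the prior. In both games, welfare is $1$ at a productive action outside its forbidden state and at most $3/4$ otherwise. In particular, $W^*(\Gamma_k')=1$.

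\begin{lemma}\label{lem:pay}
Let $\Gamma$ be $\Gamma_k$ or $\Gamma_k'$. Suppose that, for every $\delta>0$, some deterministic sender scheme has a continuation equilibrium in which the sender's net payoff and net welfare are both at least $1-\delta$. Then $\Mach$ does not reject $k$.
\end{lemma}

\begin{proof}
Fix such an equilibrium, and define $h_t$ and $\mu_t$ as in Appendix~\ref{app:sound}. Constants in $O(\cdot)$ depend only on $\Gamma$, and not on the scheme. Let $a$ be the action played and $\Pi\geq0$ the sender's total realized payment. Let $\chi$ be the indicator that $a$ is not productive. Write $a=(\lambda,g)$ if $\chi=0$, and put $g:=0$ if $\chi=1$.

\medskip\noindent\textbf{Beliefs are nearly exact and payments are small.}
Welfare before payments is at least $1-\delta$. So, except with probability $O(\delta)$, the action is productive and the state is not forbidden. The receiver's net payoff is at most $\delta$.

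The receiver could replace each productive action by the best challenge with the same label. Incoming transfers are nonnegative, so \eqref{eq:challenge} gives
\[
\delta\geq4\gamma\,\E\big[(1-\chi)\|\mu_\infty-\mu_\lambda\|_1\big]-O(\delta).
\]
Thus $D:=\chi+(1-\chi)\|\mu_\infty-\mu_\lambda\|_1$ satisfies $\E D=O(\delta)$. The sender's payoff before payments is then $1+O(\delta)$, which gives $\E\Pi=O(\delta)$.

Let $\bar g$ and $\bar D$ be the conditional means of $g$ and $D$ given the transcript. Choose a label $\lambda^*=(j^*,s^*)$ whose belief is nearest to $\mu_\infty$. Its distance is at most $2\bar D$. The beliefs of distinct labels are at least $2\kappa$ apart, so productive actions with other labels have conditional probability at most $\bar D/\kappa$. Hence $\bar g$ is within $O(\bar D)$ of a vector of $C_{j^*}$ of mass at most one. Writing $x(\mu)$ for the first component of $\Phi$, we conclude that
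\begin{equation}\label{eq:near}
\E\dist\big((x(\mu_\infty),\bar g),T\big)=O(\delta).
\end{equation}

\noindent\textbf{An exact bimartingale.}
Let $\sigma$ be the first step at which some data state has posterior below $\kappa/2$. For data states, $|\mu_t(\theta)-\kappa|\leq\E[D\mid h_t]$. The maximal inequality therefore gives $\Pr(\sigma<\infty)=O(\delta)$.

For a data state $\theta$ and $t<\sigma$, let $v_{t,\theta}$ be the net equilibrium payoff of type $\theta$ from $h_t$. From step $\sigma$ onward, keep its previous value. At a sender step before $\sigma$, type $\theta$ sends the observed message with positive probability. Her optimality implies that $v_{t,\theta}$ does not change. Step $\sigma$ is also a sender step, and receiver steps preserve the mean. Hence $(\mu_{t\wedge\sigma},v_t)$ is a bimartingale. Only the data coordinates of $v_t$ enter $\Phi$, so $(x_t,y_t):=\Phi(\mu_{t\wedge\sigma},v_t)$ is a well-defined bimartingale.

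\medskip\noindent\textbf{Its error is small.}
Fix $\theta=(i,s)$ and let $\bar v_t:=1+s\gamma\,\E[g_i\mid h_t]$, a bounded martingale. For $t<\sigma$,
\[
\mu_t(\theta)v_{t,\theta}
=\E[\mu_\infty(\theta)u_S(\theta,a)\mid h_t]-\E[\ind{\text{the state is }\theta}\Pi\mid h_t].
\]
Here $\mu_\infty(\theta)=\kappa+O(D)$, $u_S(\theta,a)=1+s\gamma g_i+O(\chi)$, and $\mu_t(\theta)\geq\kappa/2$. It follows that $|v_{t,\theta}-\bar v_t|=O(\E[D+\Pi\mid h_t])$. So, for every $t$, including $t=0$,
\[
\E\big[\ind{t<\sigma}|v_{t,\theta}-\bar v_t|\big]=O(\delta).
\]
Both $v_{t,\theta}$ and $\bar v_t$ are martingales, and their initial values differ by $O(\delta)$. Subtracting the part with $t<\sigma$ gives
\[
\E[\ind{t\geq\sigma}v_{t,\theta}]=\E[\ind{t\geq\sigma}\bar v_t]+O(\delta)=O(\delta).
\]
Payments are nonnegative, so $v_{t,\theta}$ is bounded above by the largest original payoff. Hence $\E[\ind{t\geq\sigma}|v_{t,\theta}|]=O(\delta)$ as well.

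We have shown that $\E\|y_t-\E[g\mid h_t]\|=O(\delta)$, uniformly in $t$. By \eqref{eq:near} and martingale convergence, a sufficiently late truncation of $(x_t,y_t)$ has error $O(\delta)$ with respect to $T$. It starts at $(\hat o,y_0)$, where $y_0=\E g+O(\delta)$ is bounded and has mass $1+O(\delta)$. Letting $\delta\to0$ gives a point $(\hat o,y)\in\Hull(T)$ with $m(y)=1$. By Lemmas~\ref{lem:sound} and~\ref{lem:machine}, $\Mach$ does not reject $k$.
\end{proof}

\paragraph{Part (a).}
In $\Gamma_k$, the safe action secures the receiver at least $0$ under every sender commitment. The sender's payoff is therefore at most net welfare, which is at most $1$. The mediated equilibrium of Theorem~\ref{thm:talk}(a) is an obedient persuasion scheme, so Remark~\ref{rem:lottery} gives $\OPT_{S,\Delta}^\infty(\Gamma_k)=1$.

If $\Mach$ does not reject $k$, the zero scheme gives the sender $1$ by Theorem~\ref{thm:talk}(b). Conversely, if $\OPT_S^\infty(\Gamma_k)=1$, the hypothesis of Lemma~\ref{lem:pay} holds, so $\Mach$ does not reject $k$.

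\paragraph{Part (b).}
Suppose that $\Mach$ does not reject $k$. The equilibrium of Appendix~\ref{app:complete} uses only productive actions, even after sender deviations, so it is also an equilibrium in $\Gamma_k'$. Prescribe it after the zero scheme. After every other scheme, let the players ignore all messages and let the receiver take an action that is optimal under the prior. The sender then gets at most $1$ from any deviation at the commitment stage. This is an efficient equilibrium of the extension.

In any equilibrium of the extension, the sender gets at least $1$. She can choose the zero scheme and send fixed messages, which makes the action independent of the state. If equilibrium welfare could approach $1$, the hypothesis of Lemma~\ref{lem:pay} would hold. Hence welfare is bounded away from $1$ when $\Mach$ rejects $k$.

\section{Proof of Corollary~\ref{cor:repeated}}\label{app:repeated}

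Take $\Mach=\Mach_0$. Use $\Gamma_k$ as the stage game, giving the sender two actions that do not affect payoffs. Her minmax value is $0$ at every belief, so (H1) follows from (H3). The receiver's minmax value is the convex function $\max_au_R(\mu,a)$. Conditions (H2) and (H3) therefore say that $(\mu,v)\in G$ and $\beta=\max_au_R(\mu,a)$. Here we use that all stage payoffs are at most $2/\kappa$ in absolute value.

If $\Mach_0$ rejects $k$, truncating Hart's martingale shows that every equilibrium payoff vector $v_0$ has $(p,v_0)\in\Hull(G)$. By Lemma~\ref{lem:zero}, $v_0=0$.

If $\Mach_0$ accepts $k$, take the beliefs and the sender's continuation payoffs from Appendix~\ref{app:complete}, together with $\beta_t\equiv0$. After inserting idle steps so that splits and coins alternate, they form a martingale with all of Hart's properties and with $p\cdot v_0=1$. An algorithm distinguishing the two cases would separate the accepted inputs of $\Mach_0$ from the rejected ones.

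\end{document}
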